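\documentclass[12pt]{amsart}

\usepackage[margin=1.25in]{geometry}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Open Problem}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\ep}{\varepsilon}
\newcommand{\MA}{\mathcal{M}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}

\begin{document}

\title[Tropical and Monge--Amp\`ere limits of the sandpile]{Tropical and Monge--Amp\`ere limits of the Abelian sandpile}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit, in every dimension, of sparse perturbations of the maximal stable sandpile on a convex domain. A fixed number of added grains produces a tropical hypersurface, which extends a planar theorem of Kalinin and Shkolnikov. Any diverging number of random grains that is small compared with the volume produces the solution of a Monge--Amp\`ere equation. Both proofs are built on the touching argument that Pegden and Smart used for the stability of patterns.
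\end{abstract}

\maketitle

\section{Introduction}

Fix $d \geq 2$ and a bounded open convex set $\Omega \subseteq \R^d$, and write $\Omega_n = \Z^d \cap n\Omega$. Given $\eta : \Omega_n \to \N = \{0,1,\dots\}$, let $u = u[\eta]$ be the smallest function $\Z^d \to \N$ such that
\begin{equation}
\label{e.fde}
\Delta u + \eta \leq 0 \quad \mbox{in } \Omega_n,
\end{equation}
where $\Delta u(x) = \sum_{y \sim x} (u(y) - u(x))$. Over the reals this problem is linear, and one unit of $\eta$ produces a Green's function. Over the integers, one unit produces a nearly piecewise affine function with height of order $n$, and different units interact strongly. We identify this interaction when $\eta$ is sparse.

Problem \eqref{e.fde} describes the sandpile of Bak, Tang, and Wiesenfeld \cite{BTW}, started from its maximal stable state. Put $2d-1$ grains on every site of $\Omega_n$ and add $\eta$. A site holding at least $2d$ grains topples, passing one grain to each neighbor, and grains that leave $\Omega_n$ are lost. Then $u$ counts the topplings at each site, and the process ends in the state
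\begin{equation*}
s = 2d - 1 + \eta + \Delta u.
\end{equation*}
We call a site a \emph{defect} if $s \neq 2d-1$ there.

Caracciolo, Paoletti, and Sportiello \cite{CPS} observed that defects in the plane line up along thin strings. Kalinin and Shkolnikov \cite{KS1,KS2,KS3} proved that, for $d=2$ and finitely many added grains, the strings converge to a tropical curve. The limiting dynamics was then studied as a continuous model of self-organized criticality \cite{PNAS}. Their proof follows the relaxation wave by wave and relies on an analysis of the strings and their junctions. Kalinin \cite{K1,K2} has developed parts of this theory for $d \geq 3$, but to our knowledge the scaling limit has remained open there.

A second question is what happens when the number of grains grows. Kalinin, Lupercio, Serrano, and Shkolnikov \cite{KLSS} showed that the planar tropical model converges to a Monge--Amp\`ere equation as the number of points increases.\footnote{The description of \cite{KLSS} is from memory. None of our proofs depends on it.} This transfers to the sandpile when $n$ is taken sufficiently large in terms of the points. At the other extreme, random configurations of positive density have a scaling limit by work of Bou-Rabee \cite{BR}, which builds on \cite{PS1}, but the limiting operator is defined only implicitly.

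Our first theorem covers the entire range between finitely many grains and positive density, in all dimensions.

\begin{theorem}
\label{t.main}
Let $\rho$ be a bounded probability density on $\Omega$, and let $N = N_n$ satisfy $N \to \infty$ and $N/n^d \to 0$. Draw $X_1, \dots, X_N$ independently from $\rho$, and set $\eta_n(x) = \#\{ i : \lfloor n X_i \rfloor = x \}$ for $x \in \Omega_n$. Let $u_n = u[\eta_n]$, let $s_n$ be the final state, and let $\bar u \in C(\overline\Omega)$ be the concave Aleksandrov solution of
\begin{equation*}
\begin{cases}
\det(-D^2 \bar u) = \rho & \mbox{in } \Omega \\
\bar u = 0 & \mbox{on } \partial\Omega.
\end{cases}
\end{equation*}
The following hold as $n \to \infty$.
\begin{enumerate}
\item $\max_{x \in \Omega_n} | n^{-1} N^{-1/d} u_n(x) - \bar u(x/n) | \to 0$ in probability.
\item $n^{1-d} N^{-1/d} \sum_x (2d-1-s_n(x)) \delta_{x/n} \to -\Delta \bar u$ in probability, as distributions on $\Omega$.
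\item With probability tending to one, for all $r \geq 1$, the fraction of $\Omega_n$ within distance $r$ of a defect is at most $C (r N^{1/d}/n)^{1/2}$, where $C$ depends only on $\Omega$.
\end{enumerate}
\end{theorem}

For example, drop $p$ grains per site uniformly on the ball of radius $n$, with $n^{-d} \ll p \ll 1$. Then $u_n(x) = \frac12 p^{1/d} (n^2 - |x|^2) + o(p^{1/d} n^2)$, and the mean height in the bulk falls to
\begin{equation*}
2d - 1 - (d + o(1)) \, p^{1/d}.
\end{equation*}
Since $p$ may vanish arbitrarily slowly, this includes sending $n \to \infty$ first and $p \to 0$ second. We believe Theorem \ref{t.main} is new even for $d = 2$.

To state the result for finitely many grains, call a concave function \emph{tropical} if it is locally the minimum of finitely many affine functions with gradients in $\Z^d$. Its \emph{corner locus} $V(F)$ is the set where it is not differentiable. For finite $P \subseteq \Omega$, let $F_P$ be the smallest nonnegative tropical function on $\Omega$ with $P \subseteq V(F_P)$. Call $Y \subseteq \R^d$ \emph{generic} if $\sum_i m_i \cdot y_i \neq 0$ whenever $y_1, \dots, y_j \in Y$ are distinct and $m_1, \dots, m_j \in \Z^d$ sum to zero but do not all vanish. This property is translation invariant, and almost every finite set has it.

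\begin{theorem}
\label{t.tropical}
Let $P \subseteq \Omega$ be finite. For $p \in P$, choose sites $p_n$ with $p_n/n \to p$, and add one grain at each. If $P$ is generic, then the following hold as $n \to \infty$.
\begin{enumerate}
\item $\max_{x \in \Omega_n} | n^{-1} u_n(x) - F_P(x/n) | \to 0$.
\item If $K \subseteq \Omega \setminus V(F_P)$ is compact, then $nK$ has no defects for large $n$.
\item $n^{1-d} \sum_x (2d-1-s_n(x)) \delta_{x/n} \to -\Delta F_P$ as distributions on $\Omega$.
\end{enumerate}
For arbitrary $P$, the same holds for some choice of sites with $p_n - np$ bounded.
\end{theorem}

The measure $-\Delta F_P$ is surface measure on $V(F_P)$, weighted by the length of the jump of the gradient. Thus the rescaled defects converge to the tropical hypersurface $V(F_P)$ inside $\Omega$. We also obtain the many-point limit of the tropical model in every dimension.

\begin{corollary}
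\label{c.many}
Let $P_N \subseteq \Omega$ be generic sets of $N$ points whose empirical measures converge weakly to a probability measure $\mu$ on $\Omega$. Then $N^{-1/d} F_{P_N}$ converges uniformly to the concave Aleksandrov solution of $\det(-D^2 \bar u) = \mu$ that vanishes on $\partial\Omega$.
\end{corollary}

Our proof of Theorem \ref{t.main} uses compactness at the scale $nN^{-1/d}$ of the spacing between grains, and so it leaves the following question.

\begin{problem}
Find the rate of convergence in Theorem \ref{t.main}, and show that the defects seen at scale $nN^{-1/d}$ from a typical site converge in law.
\end{problem}

The starting point is an idea of Pegden and Smart \cite[Section 3]{PS2}. They bend a periodic solution slightly and slide it until it touches the toppling function. Integrality forces exact agreement on a ball around the contact point, and the touching map is nearly injective, so such balls are plentiful. We apply this idea to affine functions with integer slopes, where it works in all dimensions. It shows that every limit at linear scale is tropical, with no need to classify strings or junctions, and this gives Theorem \ref{t.tropical}.

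The Monge--Amp\`ere equation then expresses that there is one integer slope per grain. A burning argument shows that there are at most this many slopes. For the reverse inequality, we use near injectivity to find a contact point around which the grains look like a typical Poisson sample, and we count slopes there. The selection of a typical contact point follows \cite[Section 5]{PS2}, which in turn draws on Caffarelli and Souganidis \cite{CS}.

\section{Preliminaries}

\subsection{Least action}

That the toppling function is the smallest solution of \eqref{e.fde} is the least action principle \cite{FLP}. We use two consequences. First, if an integer-valued $H$ is nonnegative on $\Omega_n$ and its neighbors and $\Delta H + \eta \leq 0$ in $\Omega_n$, then $u[\eta] \leq H$ in $\Omega_n$. Second,
\begin{equation}
\label{e.subadditive}
\eta' \leq \eta + \eta'' \quad \mbox{implies} \quad u[\eta'] \leq u[\eta] + u[\eta''].
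\end{equation}

Our competitors have the form $H(x) = \min_k (k \cdot x + a_k)$ with $k \in \Z^d$ and $a_k \in \Z$. If $K$ is the set of $k$ that attain the minimum at $x \in \Z^d$, then
\begin{equation*}
H(x+e_i) + H(x-e_i) - 2H(x) \leq \min_{k \in K} k_i - \max_{k \in K} k_i.
\end{equation*}
If $\#K > m^d$, then some coordinate takes more than $m$ values on $K$. Hence, for $m \in \N$,
\begin{equation}
\label{e.tie}
\#K > m^d \quad \mbox{implies} \quad \Delta H(x) \leq -m.
\end{equation}

\subsection{Tropical functions}

Let $\partial F(x)$ be the set of supergradients of a concave function $F$ at $x$. If $F$ is tropical, we call the elements of $\Z^d \cap \partial F(x)$ its \emph{slopes} at $x$. The corner locus consists of the points with two or more slopes, and $F$ is affine near every other point. The next lemma is known \cite{KS2,K1}, and we include a short proof.

\begin{lemma}
\label{l.series}
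The function $F = F_P$ exists and extends continuously by zero to $\partial\Omega$. On $\overline\Omega$ it is the infimum over $k \in \Z^d$ of
\begin{equation*}
\ell_k(x) = k \cdot x + a_k, \qquad a_k = \sup_{y \in \Omega} (F(y) - k \cdot y).
\end{equation*}
\end{lemma}

\begin{proof}
Call a nonnegative tropical function with corners on $P$ a competitor. One example is $C - \sum_{p \in P} |x_1 - p_1|$. Let $F$ be the infimum of all competitors. Each competitor is an infimum of affine functions with integer gradients, so $F = \inf_k \ell_k$ in $\Omega$. Since $\ell_k \geq 0$ in $\Omega$, we have $\ell_k(x) \geq |k| \dist(x,\partial\Omega)$. Thus the infimum is locally finite and $F$ is tropical.

For $p \in P$, take competitors $F_j$ with $F_j(p) \to F(p)$. Each has two slopes at $p$, of length at most $F_j(p)/\dist(p,\partial\Omega)$. Along a subsequence these are constant, and then they are slopes of $F$ at $p$. Thus $F$ is a competitor.

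For all but finitely many $k$, the function $\ell^0_k(x) = \sup_{y \in \Omega} k \cdot (x-y)$ exceeds $F$ on $P$. Then $\min\{F,\ell^0_k\}$ is a competitor, so $F \leq \ell_k \leq \ell^0_k$. Let $\nu$ be an inner normal at $x_0 \in \partial\Omega$. By Dirichlet's approximation theorem, there are arbitrarily long $k \in \Z^d$ within distance $\ep$ of the ray $\R_+ \nu$. These satisfy $\ell^0_k(x_0) \leq \ep \diam \Omega$, which proves the claims at the boundary.
\end{proof}

Genericity enters only through the following observation. Arguments of this kind are familiar from tropical enumerative geometry \cite{M}.

\begin{lemma}
\label{l.forest}
Let $F$ be tropical on an open convex set containing a finite generic set $Y$. The bipartite graph joining each $y \in Y$ to the slopes of $F$ at $y$ is a forest. If $Y \subseteq V(F)$, then $\#Y \leq \#(\Z^d \cap \partial F(Y))$.
\end{lemma}

\begin{proof}
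Consider a cycle $k_1, y_1, k_2, \dots, k_j, y_j, k_{j+1} = k_1$. The supporting affine functions with slopes $k_i$ and $k_{i+1}$ agree at $y_i$. Summing over $i$ gives $\sum_i (k_i - k_{i+1}) \cdot y_i = 0$, contrary to genericity. If $Y \subseteq V(F)$, then the forest has at least $2\#Y$ edges, and a forest has no more edges than vertices.
\end{proof}

\subsection{The Monge--Amp\`ere equation}

For a concave function $f$ on $\Omega$, the formula $\MA f(E) = |\partial f(E)|$ defines a Borel measure. The set of vectors that are supergradients of $f$ at two different points is Lebesgue null. We need the following standard facts.

\begin{proposition}[{\cite[Chapter 2]{F}, \cite{CNS}}]
\label{p.ma}
Let $U \subseteq \R^d$ be bounded, open, and convex.
\begin{enumerate}
\item If $f, g \in C(\overline U)$ are concave, $\MA f \leq \MA g$, and $f \leq g$ on $\partial U$, then $f \leq g$.
\item For each finite measure $\mu$ on $U$, there is a unique concave $\bar u_\mu \in C(\overline U)$ that vanishes on $\partial U$ and satisfies $\MA \bar u_\mu = \mu$. Moreover, $|\bar u_\mu - \bar u_\nu| \leq C_U \| \mu - \nu \|_{TV}^{1/d}$.
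\item If $U$ is smooth and uniformly convex and $\mu$ has a positive density in $C^\infty(\overline U)$, then $\bar u_\mu \in C^\infty(\overline U)$ and $D^2 \bar u_\mu$ is negative definite.
\end{enumerate}
\end{proposition}

The function $\bar u_\mu$ is the Aleksandrov solution. The estimate in (2) follows from (1), the inequality $\MA(f+g) \geq \MA f + \MA g$, and Aleksandrov's maximum principle.

\subsection{Notation}

We write $|x|$, $|x|_1$, and $|x|_\infty$ for the $\ell^2$, $\ell^1$, and $\ell^\infty$ norms. A function $v$ on $\Z^d$ is superharmonic in $X$ if $\Delta v \leq 0$ in $X$. The positive constants $C$ and $c$ may change from line to line and never depend on $n$.

\section{Stability of Affine Functions}

We first show that an integer-valued superharmonic function with small oscillation is exactly affine near most sites. This is the counterpart, for the constant pattern in any dimension, of the stability theorem in \cite{PS2}.

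\begin{theorem}
\label{t.stability}
Let $v : \Z^d \to \Z$ be superharmonic in a finite set $X$, with $0 \leq v \leq M$ in $X$, and let $r \geq 1$ be an integer. The number of $x \in X$ such that $v$ is affine on $\{ z : |z - x|_1 \leq r \}$ is at least the number of $y \in X$ with
\begin{equation}
\label{e.deep}
\dist(y, \Z^d \setminus X) > \sqrt{18 r M} + 3r.
\end{equation}
\end{theorem}

The reason is that a nonconstant integer-valued superharmonic function must descend at unit speed. The next lemma is modeled on the separation and touching lemmas of \cite[Section 3]{PS2}.

\begin{lemma}
\label{l.touch}
Let $r \geq 1$ be an integer and $k \in \Z^d$. Suppose $v : \Z^d \to \Z$ satisfies
\begin{equation*}
\Delta v(x) \leq 0 \quad \mbox{and} \quad v(x) \geq v(0) + k \cdot x - \tfrac23 |x|_1 \qquad \mbox{for } |x|_1 \leq 3r.
\end{equation*}
Then $v(x) = v(0) + k \cdot x$ for $|x|_1 \leq r$.
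\end{lemma}

\begin{proof}
Let $w(x) = v(x) - v(0) - k \cdot x$. If the conclusion fails, there is a site $x_0$ with $|x_0|_1 < r$ and $w(x_0) = 0$ that has a neighbor where $w \neq 0$. Since $\Delta w(x_0) \leq 0$, some neighbor $x_1$ has $w(x_1) \leq w(x_0) - 1$. Now $x_1$ also has a neighbor with a different value, namely $x_0$, so the step can be repeated. After $2r$ steps we reach a site $x$ with $|x|_1 < 3r$ and $w(x) \leq -2r < -\frac23 |x|_1$, a contradiction.
\end{proof}

For paraboloids of a suitable opening, the touching map is exactly injective.

\begin{proof}[Proof of Theorem \ref{t.stability}]
Let $m = 9r$. For $y$ satisfying \eqref{e.deep}, let $x_y$ minimize $v(x) + |x-y|^2/(2m)$ over $X$. Then $|x_y - y|^2 \leq 2mM$, so $X$ contains all sites within distance $3r$ of $x_y$. With $b = (y - x_y)/m$, minimality gives
\begin{equation}
\label{e.contact}
v(x_y + z) - v(x_y) \geq b \cdot z - |z|^2/(2m) \quad \mbox{for } |z|_1 \leq 3r.
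\end{equation}
Choose $k \in \Z^d$ with $|k - b|_\infty \leq \frac12$. The right side of \eqref{e.contact} is at least $k \cdot z - \frac23 |z|_1$. By Lemma \ref{l.touch}, $v$ is affine with slope $k$ on $\{ z : |z - x_y|_1 \leq r \}$.

Taking $z = \pm e_i$ in \eqref{e.contact} now gives $|mk - mb|_\infty \leq \frac12$. Both vectors are integral, so $y = x_y + mk$. Since $k$ is the slope of $v$ at $x_y$, the site $x_y$ determines $y$.
\end{proof}

The same lemma identifies all limits at linear scale. No upper bound or equicontinuity is assumed.

\begin{theorem}
\label{t.compact}
Let $U \subseteq \R^d$ be open and convex, $L_n \to \infty$, and $v_n : \Z^d \to \Z$. Define $\bar v_n(y) = v_n(L_n y)/L_n$ on the grid $L_n^{-1} \Z^d$. Assume that, for each compact $K \subseteq U$ and all large $n$, the function $v_n$ is superharmonic in $\Z^d \cap L_n K$ and $\bar v_n \geq -C_K$ in $K$. Assume also that $\bar v_n$ is bounded along some sequence converging to a point of $U$. Then there is a tropical $F : U \to \R$ such that, along a subsequence, the following hold.
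\begin{enumerate}
\item If $y_n \to y \in U$, then $\liminf \bar v_n(y_n) \geq F(y)$. Each $y \in U$ is the limit of some $y_n$ with $\bar v_n(y_n) \to F(y)$.
\item Each $y \in U \setminus V(F)$ has a neighborhood $W$ such that $v_n$ is affine on $\Z^d \cap L_n W$ for all large $n$.
\end{enumerate}
\end{theorem}

\begin{proof}
Set $\bar v_n = +\infty$ off the grid. By the compactness of $\Gamma$-convergence \cite[Theorem 8.5]{DM}, a subsequence satisfies (1) for some lower semicontinuous $F : U \to (-\infty,+\infty]$. This $F$ is finite somewhere.

Step 1. Suppose $\varphi$ is smooth and $F - \varphi$ has a finite local minimum at $y_0$. We claim that $F$ is affine near $y_0$ with an integer gradient, and that the conclusion of (2) holds at $y_0$.

Subtracting $|y-y_0|^2$ from $\varphi$, we may assume the minimum is strict on a closed ball $B$ of radius $t$ about $y_0$. Choose $k \in \Z^d$ with $|D\varphi(y_0) - k|_\infty \leq \frac12$, and shrink $t$ so that $|D\varphi - k|_\infty \leq \frac23$ in $B$. By (1), the minimizers $y_n$ of $\bar v_n - \varphi$ over $B$ satisfy $y_n \to y_0$ and $\bar v_n(y_n) \to F(y_0)$. For large $n$, Lemma \ref{l.touch} applies to $v_n(L_n y_n + \cdot)$ with $r = \lfloor t L_n/6 \rfloor$. The claim follows.

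Step 2. We show that $F$ is concave, by a standard viscosity argument (compare \cite{ALL}). Otherwise there are a segment in $U$ and an affine function $\ell$ such that $\ell < F$ at both endpoints and $\ell > F$ at an interior point. Use coordinates $(t,y')$ along and across the segment, and let
\begin{equation*}
\varphi = \ell + \kappa t^2 - M |y'|^2.
\end{equation*}
Take $\kappa > 0$ so small that the three strict inequalities persist. On a thin closed cylinder about the segment, $F - \varphi$ is positive on the two ends by lower semicontinuity. It is positive on the lateral boundary when $M$ is large. Hence it has an interior minimum, near which $F$ is affine by Step 1. This contradicts $\kappa > 0$. Being concave on an open set and finite at one point, $F$ is finite and locally Lipschitz.

Step 3. Minimizing $F + M|y - y_0|^2$ locally for large $M$ shows that Step 1 applies at a dense set of points. In a small ball, the tangent planes at these points have integer gradients of bounded length, so there are finitely many of them. Their minimum equals $F$ on a dense subset of the ball, and hence on the ball. Thus $F$ is tropical. Off $V(F)$ it is locally affine, and Step 1 with an affine $\varphi$ gives (2).
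\end{proof}

\section{Finitely Many Grains}

Theorem \ref{t.compact} bounds the toppling function from below. For the bound from above, we round the coefficients of $F_P$.

\begin{proof}[Proof of Theorem \ref{t.tropical}]
Let $F = F_P$, $\ell_k$, and $a_k$ be as in Lemma \ref{l.series}, and let $K_p$ be the set of slopes of $F$ at $p$.

Step 1. We find integers $a_k^n$ with $a_k^n/n \to a_k$ such that, for $p \in P$ and large $n$,
\begin{equation}
\label{e.corner}
G_{n,p}(x) = \min_{k \in K_p} (k \cdot x + a^n_k) \quad \mbox{satisfies} \quad \Delta G_{n,p}(p_n) \leq -1.
\end{equation}

Suppose $P$ is generic. Root each tree of the forest in Lemma \ref{l.forest} at a slope. Put $a^n_k = \lceil n a_k \rceil$ for the roots and for all $k$ outside the forest. Moving away from a root, whenever we pass from $k$ through $p$ to $l$, put
\begin{equation*}
a^n_l = a^n_k + (k - l) \cdot p_n.
\end{equation*}
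Since $a_l = a_k + (k-l) \cdot p$, induction gives $a^n_l/n \to a_l$. All slopes in $K_p$ attain the minimum at $p_n$, so \eqref{e.tie} gives \eqref{e.corner}.

For arbitrary $P$, put $a^n_k = \lceil n a_k \rceil$ for all $k$. Then $G_{n,p}(x)$ differs by at most $1$ from $nF(p) + g(x - np)$, where $g(z) = \min_{k \in K_p} k \cdot z$. Some $i$ has $g(e_i) + g(-e_i) \leq -1$. So, for a large constant $C$, the function $t \mapsto G_{n,p}(\lfloor np \rfloor + t e_i)$ is not affine on the integers $|t| \leq C$. Choose $p_n$ on this segment where the second difference is negative. The second differences in the other directions are nonpositive, so \eqref{e.corner} holds.

Step 2. Fix $\ep > 0$. By Lemma \ref{l.series} and compactness, there is a finite set $K \supseteq \bigcup_p K_p$ with $\min_{k \in K} \ell_k \leq F + \ep$ on $\overline\Omega$. Let
\begin{equation*}
H_n(x) = \min_{k \in K} (k \cdot x + a^n_k) + \lceil \ep n \rceil.
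\end{equation*}
This function is superharmonic, and for large $n$ it is nonnegative on $\Omega_n$ and its neighbors. If $k \notin K_p$, then $\ell_k(p) > F(p)$. Hence $H_n - G_{n,p}$ is constant on $p_n$ and its neighbors for large $n$. By \eqref{e.corner} and least action,
\begin{equation*}
u_n(x) \leq H_n(x) \leq n (F(x/n) + 3\ep) \quad \mbox{for } x \in \Omega_n.
\end{equation*}

Step 3. Apply Theorem \ref{t.compact} to any subsequence of the $u_n$, with $L_n = n$ and $U = \Omega$. The limit is nonnegative and tropical. Its corner locus contains $P$, because $\Delta u_n(p_n) < 0$. It is therefore at least $F$, and it equals $F$ by Step 2. Since $u_n \geq 0$ and $F$ vanishes on $\partial\Omega$, this proves (1).

Every defect has $\Delta u_n < 0$, so part (2) of Theorem \ref{t.compact} gives (2). For (3), write $2d-1-s_n = -\Delta u_n - \eta_n$ and sum by parts against a smooth test function. The contribution of $\eta_n$ is $O(n^{1-d})$.
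\end{proof}

\section{Counting Slopes}

We now compare the number of slopes with the number of grains. The upper bound on the toppling function holds wherever the grains are placed.

\begin{theorem}
\label{t.upper}
Let $n \to \infty$ along any sequence, and let $\lambda = \lambda_n \to \infty$. Suppose the measures $\lambda^{-d} \sum_x \eta_n(x)^d \delta_{x/n}$ converge weakly to a probability measure $\mu$ on $\Omega$. Then
\begin{equation*}
\limsup_{n \to \infty} \max_{x \in \Omega_n} \left( \frac{u[\eta_n](x)}{n\lambda} - \bar u_\mu(x/n) \right) \leq 0.
\end{equation*}
\end{theorem}

Define
\begin{equation*}
\sigma(q) = \sup_{y \in \Omega} (-q \cdot y) \quad \mbox{and} \quad c_k = \lceil n \sigma(k) + |k| \rceil.
\end{equation*}
Thus $c_k$ is the least integer for which $k \cdot x + c_k \geq 0$ within distance $1$ of $n\Omega$. In $n\Omega$ we have $k \cdot x + c_k \geq |k|$. We raise as few of these affine functions as possible, and charge each raised one to a grain. The charging scheme resembles Dhar's burning algorithm \cite{D}.

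\begin{lemma}
\label{l.burning}
For every $\eta : \Omega_n \to \N$, there are integers $a_k \geq c_k$ for $k \in \Z^d$, such that $S = \{ k : a_k > c_k \}$ is finite, and a map $\pi : S \to \Omega_n$ with the following properties.
\begin{enumerate}
\item $H(x) = \min_k (k \cdot x + a_k)$ satisfies $u[\eta] \leq H$ in $\Omega_n$.
\item Each $k \in S$ attains the minimum defining $H$ at $\pi(k)$.
\item $\# \pi^{-1}(x) \leq \eta(x)^d$ for all $x \in \Omega_n$.
\end{enumerate}
Moreover, with $C$ depending only on $\Omega$,
\begin{equation}
\label{e.abp}
u[\eta] \leq H \leq C n \Big( \sum_x \eta(x)^d \Big)^{1/d} \quad \mbox{in } \Omega_n,
\end{equation}
and the second inequality holds throughout $n\Omega$.
\end{lemma}

\begin{proof}
Step 1. For integers $a_k \geq c_k$, let $K(x)$ be the set of $k$ that minimize $k \cdot x + a_k$. Call $(a_k)$ admissible if $a_k = c_k$ for all but finitely many $k$ and $\#K(x) > \eta(x)^d$ for all $x \in \Omega_n$. By \eqref{e.tie} and least action, admissibility implies (1).

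To see that admissible sequences exist, let $G(x) = M - \sum_z \eta(z) |x - z|_1$, with the integer $M$ so large that $G \geq 0$ within distance $1$ of $n\Omega$. Put
\begin{equation*}
a_k = \max \Big\{ c_k, \ \max_{x \in \Omega_n} (G(x) - k \cdot x) \Big\}.
\end{equation*}
Then $a_k = c_k$ for $|k| \geq M$, and $k \cdot x + a_k \geq G(x)$ in $\Omega_n$. If $k$ is a slope of $G$ at $z \in \Omega_n$, then its supporting function lies above $G$, so $G(z) - k \cdot z \geq c_k$. Hence $a_k = G(z) - k \cdot z$ and $k \in K(z)$. There are at least $(2\eta(z)+1)^d$ such slopes.

Step 2. Choose an admissible sequence that minimizes $\sum_k (a_k - c_k)$. Let $S' \subseteq S$ be nonempty, and lower $a_k$ by $1$ for all $k \in S'$. If $K(x)$ is disjoint from $S'$, then the set of minimizers at $x$ can only grow. Otherwise it becomes $K(x) \cap S'$. The new sequence is not admissible, so some $x \in \Omega_n$ satisfies
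\begin{equation*}
1 \leq \#(K(x) \cap S') \leq \eta(x)^d.
\end{equation*}
Starting from $S' = S$, set $\pi = x$ on $K(x) \cap S'$, remove this set from $S'$, and repeat. Once $x$ has been used, $K(x)$ is disjoint from what remains, so no site is used twice. This proves (2) and (3).

Step 3. Let $T = \sum_x \eta(x)^d$, so that $\#S \leq T$. The cube $|k|_\infty \leq T^{1/d}$ has more than $T$ lattice points, so it contains some $k \notin S$. Then $H \leq k \cdot x + c_k \leq C n |k|$ in $n\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t.upper}]
Let $H_n$, $S_n$, and $\pi_n$ come from Lemma \ref{l.burning}, and put $h_n(x) = H_n(nx)/(n\lambda)$. These functions are concave, nonnegative, and uniformly bounded on $\Omega$. Pass to a subsequence converging locally uniformly to a concave $h$. It is enough to show that the convergence is uniform and that $h \leq \bar u_\mu$.

Step 1. Consider the open set
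\begin{equation*}
Q = \{ q \in \R^d : q \cdot x + \sigma(q) < h(x) \mbox{ for some } x \in \Omega \}.
\end{equation*}
We have $a_k \geq H_n(x) - k \cdot x$ in $n\Omega$, and $c_k/(n\lambda) - \sigma(k/\lambda) \to 0$ uniformly for bounded $k/\lambda$. Hence, for each compact $Q' \subseteq Q$ and all large $n$,
\begin{equation}
\label{e.raised}
\Z^d \cap \lambda Q' \subseteq S_n.
\end{equation}
Since $\#S_n \leq (1 + o(1)) \lambda^d$, it follows that $|Q| \leq 1$.

For fixed $x$ with $h(x) > 0$, the set of $q$ with $q \cdot x + \sigma(q) < h(x)$ is convex. It contains the open ball of radius $h(x)/\diam\Omega$ about $0$. It also contains a segment of length $h(x)/\dist(x,\partial\Omega)$, along the inner normal at the boundary point nearest to $x$. Therefore $h(x)^d \leq C \dist(x,\partial\Omega)$, and $h$ extends continuously by zero to $\partial\Omega$.

Fix $x_0 \in \Omega$. Concavity and nonnegativity give $(1-\ep) h_n(x) \leq h_n((1-\ep) x + \ep x_0)$ for $x \in \Omega$, and the last argument stays in a compact subset of $\Omega$. Together with $h_n \geq 0$, this shows that $h_n \to h$ uniformly in $\Omega$.

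Step 2. Let $K \subseteq U$ with $K$ compact and $U$ open and compactly contained in $\Omega$. For almost every $q \in \partial h(K)$, the function $h(x) - q \cdot x$ has exactly one maximizer in $\Omega$, and it lies in $K$. By concavity there is no maximizer on $\partial\Omega$, so $q \in Q$. By \eqref{e.raised} and uniform convergence, there is a ball $W$ about $q$ such that, for large $n$, every $k \in \Z^d \cap \lambda W$ lies in $S_n$ and all maximizers of $h_n(x) - \lambda^{-1} k \cdot x$ over $\Omega$ lie in $U$. By Lemma \ref{l.burning}(2), $\pi_n(k)/n$ is such a maximizer.

For any finite union $W'$ of these balls, Lemma \ref{l.burning}(3) now gives
\begin{equation*}
|W'| = \lim_{n \to \infty} \lambda^{-d} \#(\Z^d \cap \lambda W') \leq \limsup_{n \to \infty} \lambda^{-d} \sum_{x \in nU} \eta_n(x)^d \leq \mu(\overline U).
\end{equation*}
Thus $|\partial h(K)| \leq \mu(\overline U)$. Shrinking $U$ to $K$ gives $\MA h \leq \mu$, and Proposition \ref{p.ma} gives $h \leq \bar u_\mu$.
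\end{proof}

For the tropical model, the opposite inequality comes directly from Lemma \ref{l.forest}.

\begin{proof}[Proof of Corollary \ref{c.many}]
Let $\lambda = N^{1/d}$ and $f_N = F_{P_N}/\lambda$. For each $N$, add grains at the sites $\lfloor np \rfloor$ for $p \in P_N$. Choose $n = n(N)$ so large that these sites are distinct and that, by Theorem \ref{t.tropical}, each $y \in \Omega$ has a site $x \in \Omega_n$ with $|x/n - y| \leq 1/N$ and $|u_n(x)/n - F_{P_N}(y)| \leq 1$. Theorem \ref{t.upper} gives $0 \leq f_N \leq \bar u_\mu + o(1)$. So every subsequence has a further subsequence converging uniformly to a concave $f \in C(\overline\Omega)$ with $0 \leq f \leq \bar u_\mu$.

Let $U$ be open and compactly contained in $\Omega$. Lemma \ref{l.forest} gives
\begin{equation*}
\#(P_N \cap U) \leq \#(\Z^d \cap \lambda \, \partial f_N(\overline U)).
\end{equation*}
The sets $\partial f_N(\overline U)$ eventually lie in any given neighborhood of the compact set $\partial f(\overline U)$. Hence $\mu(U) \leq \MA f(\overline U)$. It follows that $\mu \leq \MA f$, and so $f \geq \bar u_\mu$.
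\end{proof}

For the sandpile we need a local form of this count, valid at a contact point. Say that a locally finite $Y \subseteq \R^d$ has \emph{density} $\theta$ if $R^{-d} \sum_{y \in Y} \delta_{y/R}$ converges vaguely to $\theta \, dy$ as $R \to \infty$. This property is also translation invariant.

\begin{lemma}
\label{l.density}
Let $A$ be positive definite, and let $F$ be tropical on $\R^d$ with $-\frac12 y \cdot Ay \leq F(y) \leq 0$. If a generic set $Y \subseteq V(F)$ has density $\theta$, then $\theta \leq \det A$.
\end{lemma}

\begin{proof}
Let $A' = A + \ep I$ and $w(y) = F(y) + \frac12 y \cdot A'y$, so that $\frac{\ep}{2} |y|^2 \leq w(y) \leq \frac12 y \cdot A'y$. Suppose $k$ is a slope of $F$ at $y$, with supporting function $\ell$. The quadratic $\ell(z) + \frac12 z \cdot A'z$ lies above $w$, equals $w$ at $y$, and is smallest at $z_k = -(A')^{-1} k$. Hence $w(z_k) \leq w(y)$. The map $k \mapsto z_k$ is injective with values in the lattice $Z = (A')^{-1} \Z^d$. By Lemma \ref{l.forest},
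\begin{equation*}
\#(Y \cap \{ w < t \}) \leq \#(Z \cap \{ w < t \}) \quad \mbox{for all } t > 0.
\end{equation*}
Integrating over $0 < t < R^2$ gives
\begin{equation*}
\sum_{y \in Y} f_R(y/R) \leq \sum_{z \in Z} f_R(z/R), \quad \mbox{where } f_R(y) = (1 - R^{-2} w(Ry))_+.
\end{equation*}
The functions $f_R$ are supported in a fixed ball, and their integrals are bounded below. They are uniformly Lipschitz, because the functions $R^{-2} F(Ry)$ are concave and locally uniformly bounded. Let $R \to \infty$ along a sequence for which $f_R$ converges uniformly. Since $Z$ has density $\det A'$, we obtain $\theta \leq \det A'$. Now let $\ep \to 0$.
\end{proof}

\section{Convergence to the Monge--Amp\`ere Equation}

It remains to combine the two counts with the touching argument. Throughout this section,
\begin{equation*}
\lambda = N^{1/d} \to \infty \quad \mbox{and} \quad L = n/\lambda \to \infty.
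\end{equation*}

\begin{proof}[Proof of Theorem \ref{t.main}]
Step 1. We prove the upper bound in (1), and (3). Each $\eta_n(x)$ is binomial with mean at most $C L^{-d}$. Expanding $m^d - m$ in falling factorials of order at least two gives
\begin{equation}
\label{e.multiple}
\mathbb{E} \sum_x (\eta_n(x)^d - \eta_n(x)) \leq C N L^{-d} = o(N).
\end{equation}
With the law of large numbers, this shows that $N^{-1} \sum_x \eta_n(x)^d \delta_{x/n} \to \rho \, dx$ weakly in probability. Applying Theorem \ref{t.upper} along almost surely convergent subsequences gives the upper bound in (1).

By \eqref{e.abp} and \eqref{e.multiple}, we have $u_n \leq C n\lambda$ with probability tending to one. For $1 \leq r \leq L$, apply Theorem \ref{t.stability} with $X = \Omega_n$ and radius $\lceil \sqrt d \, r \rceil + 1$. Since $\Omega$ is convex, the fraction of sites that fail \eqref{e.deep} is at most
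\begin{equation*}
C (\sqrt{r n \lambda} + r)/n \leq C (r/L)^{1/2}.
\end{equation*}
A site with $\Delta u_n = 0$ is not a defect, so (3) follows. For $r > L$ it is trivial.

Step 2. We reduce the lower bound in (1) to a comparison with a smooth function. Let $\rho' \in C^\infty(\overline\Omega)$ be a positive probability density with $\| \rho - \rho' \|_{L^1} \leq \ep$. Couple the two samples so that each pair of points differs with probability at most $\ep$. The configuration $\eta'' = (\eta_n' - \eta_n)_+$ is at most $\eta_n'$. So, by \eqref{e.multiple} for $\eta_n'$, it satisfies $\sum_x \eta''(x)^d \leq 2\ep N$ with probability tending to one. Then \eqref{e.subadditive} and \eqref{e.abp} give
\begin{equation*}
u[\eta_n] \geq u[\eta_n'] - C \ep^{1/d} n\lambda.
\end{equation*}
By Proposition \ref{p.ma}(2), we may therefore assume that $\rho$ is smooth and positive on $\overline\Omega$.

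Fix $\ep \in (0,1)$. Choose a smooth uniformly convex domain $U$, compactly contained in $\Omega$, with $\bar u \leq \ep$ outside $U$. Let $\psi \in C^\infty(\overline U)$ be the concave solution of
\begin{equation*}
\det(-D^2 \psi) = (1-\ep) \rho \mbox{ in } U, \qquad \psi = 0 \mbox{ on } \partial U.
\end{equation*}
By comparison, $\psi \geq (1-\ep)^{1/d} \bar u - \ep$ in $U$. Write $\Psi(x) = n\lambda \psi(x/n)$ and $U_n = \Z^d \cap nU$. Since $u_n \geq 0$, it suffices to show, for every $\delta > 0$, that the event
\begin{equation}
\label{e.bad}
\min_{U_n} (u_n - \Psi) < -\delta n\lambda
\end{equation}
has probability tending to zero. Suppose instead that its probability is bounded below along a subsequence. Constants may now depend on $\psi$ and $\delta$.

Step 3. We show that, on the event \eqref{e.bad}, a positive fraction of the sites of $U_n$ lie within distance $L$ of a contact point. Let $\delta' = \delta/(4 \sup_\Omega |x|)$. By a contact point we mean a minimizer $x_q$ of $u_n(x) - \Psi(x) - q \cdot x$ over $U_n$, for some $q \in \R^d$ with $|q| \leq \delta' \lambda$.

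Since $|q \cdot x| \leq \delta n\lambda/4$ and $u_n \geq 0$, every contact point satisfies $\psi(x_q/n) > \delta/2$. It is therefore at distance at least $cn$ from the boundary of $nU$. Let $b_q = q + D\Psi(x_q)$. Taylor's theorem gives, for $y \in \Z^d$ with $|y| \leq cn$,
\begin{equation}
\label{e.taylor}
u_n(x_q + y) - u_n(x_q) \geq b_q \cdot y + \frac{y \cdot D^2\psi(x_q/n) \, y}{2L} - \frac{C|y|^3}{Ln}.
\end{equation}
Choose $k_q \in \Z^d$ with $|k_q - b_q|_\infty \leq \frac12$, and let $r = \lfloor c_0 L \rfloor$ for a small constant $c_0 \in (0,1)$. For $|y|_1 \leq 3r$, the right side of \eqref{e.taylor} is at least $k_q \cdot y - \frac23 |y|_1$. Lemma \ref{l.touch} gives
\begin{equation}
\label{e.flat}
u_n(x_q + y) = u_n(x_q) + k_q \cdot y \quad \mbox{for } |y|_1 \leq r.
\end{equation}

Partition $\Z^d$ into cubes of side $\lfloor r/(2d) \rfloor$. If $x_q$ and $x_{q'}$ lie in the same cube, then \eqref{e.flat} forces $k_q = k_{q'}$. Since $|D^2 \Psi| \leq C/L$, it follows that
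\begin{equation*}
|q - q'| \leq |b_q - b_{q'}| + |D\Psi(x_q) - D\Psi(x_{q'})| \leq C.
\end{equation*}
The vectors $q$ fill a ball of radius $\delta'\lambda$, so at least $c\lambda^d$ cubes contain contact points. These cubes lie in $U_n$ for large $n$ and have diameter at most $L$. Together they contain at least $c \lambda^d L^d = c n^d$ sites.

Step 4. We select a typical contact point. Choose $z_n$ uniformly from $U_n$, independently of the grains, and let
\begin{equation*}
Y_n = \sum_x \eta_n(x) \, \delta_{(x - z_n)/L}.
\end{equation*}
Let $E_n$ be the event that \eqref{e.bad} holds and some contact point lies within distance $L$ of $z_n$. It is determined by the pair $(z_n/n, Y_n)$, and by Step 3 its probability is bounded below along our subsequence.

Since $N(L/n)^d = 1$, $L \to \infty$, and $\rho$ is continuous, the Poisson limit theorem shows that $(z_n/n, Y_n)$ converges in law to a pair $(\xi, Y)$. Here $\xi$ is uniform in $U$ and, given $\xi$, the set $Y$ is a Poisson process on $\R^d$ of intensity $\rho(\xi)$. Almost surely, $Y$ is generic and has density $\rho(\xi)$.

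By Skorokhod's representation theorem, we may assume that the convergence is almost sure, in the vague topology. With positive probability, $E_n$ occurs infinitely often. Fix an outcome with all of these properties, and pass to a subsequence along which $E_n$ occurs.

Step 5. We blow up. Let $x_n$ be a contact point within distance $L$ of $z_n$, with associated vectors $b_n$ and $k_n$. Then $x_n/n \to \xi$. Along a further subsequence, $(z_n - x_n)/L \to \zeta$ and $b_n - k_n \to b$. Define
\begin{equation*}
v_n(y) = u_n(x_n + y) - u_n(x_n) - k_n \cdot y \quad \mbox{and} \quad A = -D^2\psi(\xi).
\end{equation*}
By \eqref{e.taylor} and $n/L \to \infty$, Theorem \ref{t.compact} applies on all of $\R^d$ at scale $L$. It yields a tropical function $F$ with
\begin{equation*}
F(y) \geq b \cdot y - \tfrac12 y \cdot Ay.
\end{equation*}
By \eqref{e.flat}, $F$ vanishes near the origin. Hence $b = 0$, and $F \leq 0$ by concavity.

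Each point of $Y + \zeta$ is a limit of points $y_n/L$ such that $x_n + y_n$ carries a grain, and so $\Delta v_n(y_n) < 0$. By part (2) of Theorem \ref{t.compact}, $Y + \zeta \subseteq V(F)$. Lemma \ref{l.density} now gives
\begin{equation*}
\rho(\xi) \leq \det A = (1-\ep) \rho(\xi),
\end{equation*}
which is impossible. This completes the proof of (1).

Step 6. Write $2d-1-s_n = -\Delta u_n - \eta_n$ and sum by parts against $\varphi(x/n)$, where $\varphi \in C_c^\infty(\Omega)$. After division by $n^{d-1} \lambda$, the first term converges in probability to $-\int \bar u \, \Delta\varphi$ by (1). The second is $O(N/(n^{d-1}\lambda)) = O(L^{1-d})$, which tends to zero. This proves (2).
\end{proof}

\end{document}
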